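\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[The KP-I lump and transonic solitons]{Absence of internal modes for the KP-I lump and asymptotic stability in the mean of transonic Gross--Pitaevskii solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the linearized KP-I equation at the lump has no square integrable mode with nonzero real frequency. We use this to prove that the minimizing traveling waves of small momentum of the planar Gross--Pitaevskii equation are asymptotically stable in the mean, for arbitrary small perturbations in the energy space. In particular, there are no breathers near them.
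\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Long waves of small amplitude in a planar medium with positive dispersion are governed by the KP-I equation
\[
\partial_x\big(\partial_tu+\partial_x^3u+3\partial_x(u^2)\big)-\partial_y^2u=0 .
\]
Its basic localized solution is the lump $Q(x-t,y)$ of \cite{Man}, where
\[
Q=2\partial_x^2\ln\tau,\qquad \tau=x^2+y^2+3 .
\]
Liu and Wei \cite{LW} proved that $Q$ is nondegenerate, has Morse index one and is orbitally stable. Liu, Wei and Yang \cite{LWY} later identified it as the only ground state.

KP-I is integrable, but the physical models that it approximates are not expected to be. One of the motivations given in \cite{LW} for studying $Q$ is the Gross--Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\Psi+\Delta\Psi+(1-|\Psi|^2)\Psi=0\quad\text{in }\R\times\R^2 .
\end{equation}
It conserves the energy and the momentum
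\[
E(\Psi)=\int e(\Psi),\qquad e(\Psi)=|\nabla\Psi|^2+\tfrac12(1-|\Psi|^2)^2,\qquad P(\Psi)=\int(\rho-1)\nabla\theta .
\]
The last formula applies when $\Psi=\sqrt\rho\,e^{i\theta}$ does not vanish; $P$ is extended to all functions of finite energy in \cite{CM1}.

Jones, Putterman and Roberts \cite{JR,JPR} found numerically a branch of traveling waves of \eqref{GP}, which approaches the lump as the speed tends to the sound speed $\sqrt2$. They conjectured that these waves are stable. Minimizers of $E$ with prescribed $P_1=p>0$ were constructed in \cite{BGS2,CM1}. They form an orbitally stable set \cite{CM1}, and after rescaling they converge to a ground state of KP-I as $p\to0$ \cite{BGS1,CM2}. We refer to \cite{LWWY} for a construction that starts from $Q$, to \cite{CP} for uniqueness at large momentum, and to \cite{GLQW} for existence at every subsonic speed.

Orbital stability does not say what becomes of a perturbed soliton. It might oscillate forever. In one dimension this was excluded in \cite{BGSm}. In higher dimensions asymptotic stability is listed among the open problems of the Roberts programme in \cite{Maris}, and we know of no result for the transonic waves; for KP-I itself see the discussion in \cite{MMPP}. There are two obstacles. The continuous spectrum of the linearized flow fills the imaginary axis, so an internal mode would be an embedded eigenvalue, which the Morse index does not detect. Also, there are solitons of arbitrarily small energy, so a small perturbation need not scatter.

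Our first theorem deals with the former obstacle. Put
\[
\mathcal M\phi=\partial_x^2(\partial_x^2\phi-\phi+6Q\phi)-\partial_y^2\phi .
\]
The nondegeneracy theorem of \cite{LW} concerns the frequency $\omega=0$. We treat all the other real frequencies.

\begin{theorem}\label{T1}
Let $\omega\in\R\setminus\{0\}$. If $\phi\in L^2(\R^2;\mathbb C)$ and $\mathcal M\phi=i\omega\,\partial_x\phi$, then $\phi=0$.
\end{theorem}

For small $p$ the minimizer with $P_1=p$ does not vanish and is unique up to translations and constant phases (Lemma \ref{waves}). We denote it by $\psi_p$. For a small vector $P\ne0$, we let $\psi_P$ be the rotation of $\psi_{|P|}$ with momentum $P$. We measure the distance from $\Psi$ to such a wave $\psi$ by the energy of $\Psi/\psi$, which is zero exactly when $\Psi$ and $\psi$ differ by a constant phase. The main result of the paper is the following.

\begin{theorem}\label{T2}
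There is $p_0>0$ with the following property. Given $p\in(0,p_0)$ and $0<\kappa<\min(p,p_0-p)$, there are $\delta_0>0$ and a function $\Gamma$ with $\Gamma(s)\to0$ as $s\to\infty$, such that for every solution of \eqref{GP} with $E(\Psi(0)/\psi_p)<\delta_0$ there is a $C^1$ curve $a:\R\to\R^2$ for which
\[
D_R(t):=\inf_{|P-pe_1|\le\kappa,\ |h|\le1}\ \int_{B_R}e\Big(\frac{\Psi(t,\cdot+a(t)+h)}{\psi_P}\Big)
\]
satisfies
\begin{equation}\label{mean}
\frac1T\int_{t_0}^{t_0+T}D_R(t)\,dt\le\Gamma(T/R)\qquad\text{for all }t_0\in\R,\ \ T\ge R\ge1 .
\end{equation}
\end{theorem}

No decay, symmetry or extra smoothness is required of the perturbation. The convergence is strong in energy, on discs that may grow at any sublinear rate.

\begin{corollary}\label{C3}
Let $\Psi$ be as in Theorem \ref{T2}.

(i) If $R(t)\ge1$ is nondecreasing and $R(t)=o(t)$, then $D_{R(t)}(t)\to0$ as $t\to\infty$ along a set of times of density one.

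(ii) If $\sup_{t\ge0}\int_{|x-a(t)|>R}e(\Psi(t))\to0$ as $R\to\infty$, then $\Psi$ is a traveling wave.
\end{corollary}

Part (ii) is a Liouville theorem. It excludes breathers and all other localized nonstationary solutions near $\psi_p$. Theorem \ref{T2} falls short of full asymptotic stability in two respects: we do not prove convergence for \emph{all} large times, and we do not prove that the momentum of the soliton has a limit. Either would seem to require showing that radiation cannot return to the soliton infinitely often.

The proof of Theorem \ref{T1} uses explicit solutions of the transposed equation, obtained by shifting the argument of $\tau$. They are the squared eigenfunctions of the Lax pair (compare \cite{VA}), but we only need Hirota's bilinear calculus \cite{H}. Pairing them with $\phi$ gives, on each horizontal line, a Fredholm equation for $(\phi,\partial_y\phi)$. This equation depends analytically on $y$ and becomes trivial as $|y|\to\infty$.

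For Theorem \ref{T2} we combine a virial estimate with a linear rigidity statement, in the spirit of \cite{MM,KMM} and of Mourre's method \cite{Mo}. A virial identity for the quotient $\Psi/\psi$ bounds the time average of the energy of the perturbation in a large disc by a compact local quantity. After Fourier transform in time, Theorem \ref{T1} and \cite{LW} show that this quantity is only a small fraction of the same energy. Both estimates are uniform in the KP-I scaling. The far field enters only through the energy in an annulus, which is small for a suitable radius. Dividing by $\psi$ goes back to \cite{LM}, and our coordinates on the energy space are a local variant of those in \cite{G,LWZ}.

Section \ref{S2} collects the known results that we use. Theorem \ref{T1} is proved in Section \ref{S3}. Section \ref{S4} transfers it to the transonic waves, and Section \ref{S5} contains the nonlinear argument.

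\section{Preliminaries}\label{S2}

We write $\Lambda=x\partial_x+y\partial_y$, and $B_R$ is the disc of radius $R$ centered at the origin.

\subsection{The lump}
We use two facts about $Q$.

\begin{proposition}\label{lump}
(i) \cite[Theorem 1]{LW} A smooth solution of $\mathcal M\phi=0$ that tends to zero at infinity is a linear combination of $\partial_xQ$ and $\partial_yQ$.

(ii) \cite{LWY} Every ground state of KP-I with speed one is a translate of $Q$.
\end{proposition}

If $\phi\in L^2$, $\omega\in\R$ and $\mathcal M\phi=i\omega\partial_x\phi$, then $(\xi_1^4+|\xi|^2+\omega\xi_1)\hat\phi=6\xi_1^2\widehat{Q\phi}$. The quotient of the two symbols is $O(|\xi|^{-1})$ at infinity. Hence $\phi\in H^r$ for every $r$.

Let $\Theta_0=4x/\tau$, so that $\partial_x\Theta_0=Q$. Fix an even bump function $\chi_*\ge0$ supported in $B_1$, and put
\[
Z_k=-\partial_x(\chi_*\partial_x\partial_kQ),\qquad k=1,2 .
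\]
Then $\int Z_kQ=0$ by parity, and the matrix $(\int Z_k\partial_lQ)$ is positive definite.

\subsection{Minimizing traveling waves}
A traveling wave $\psi(x-ct,y)$ solves $-ic\partial_x\psi+\Delta\psi+(1-|\psi|^2)\psi=0$. If $0<c<\sqrt2$ and $\psi=\sqrt\rho\,e^{i\theta}$ does not vanish, we set
\begin{equation}\label{scale}
\begin{gathered}
\ep=\sqrt{2-c^2},\qquad s=c/\sqrt2,\qquad z=(X,Y)=(\ep x,\ep^2y/\sqrt2),\\
\eta=1-\rho=\ep^2N(z),\qquad \theta=-\frac{\ep}{\sqrt2}\Theta(z).
\end{gathered}
\end{equation}
Capital letters denote functions of $z$, and their derivatives are taken in $z$. We write $\nabla_\ep=(\partial_X,\frac\ep{\sqrt2}\partial_Y)$, and similarly $\dv_\ep$ and $\Delta_\ep$. The operator $\Lambda$ is the same in both sets of variables.

\begin{proposition}\label{known}
(i) \cite{G} Equation \eqref{GP} is globally well posed in the space of functions of finite energy. The flow is continuous, conserves $E$, and preserves the dense class of functions with $\Delta\Psi\in L^2$.

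(ii) \cite{BGS2,CM1} For each $p>0$, the energy has minimizers under the constraint $P_1=p$. They are traveling waves with $0<c<\sqrt2$. The set of minimizers is orbitally stable, for $t\in\R$, with respect to
\[
d_0(\Psi_1,\Psi_2)=\|\nabla\Psi_1-\nabla\Psi_2\|_{L^2}+\big\||\Psi_1|-|\Psi_2|\big\|_{L^2}.
\]

(iii) \cite{BGS1,CM2} Minimizers with small $p$ do not vanish, and $N,\nabla\Theta\in H^r$ for all $r$. Along any sequence of minimizers with $p\to0$ we have $\ep\to0$ and $E\to0$. After translations and along a subsequence, $N$ and $\partial_X\Theta$ converge in every $H^r$ to the same ground state of KP-I with speed one.
\end{proposition}

Let $\psi$ be a minimizer with small $p$. Then $E(\Psi_n/\psi)\to0$ if and only if $d_0(e^{i\beta_n}\Psi_n,\psi)\to0$ for some constants $\beta_n$. Indeed, either condition gives $e^{i\beta_n}\Psi_n\to\psi$ in $L^4_{loc}$ for suitable $\beta_n$. One then uses the product rule and the fact that $\nabla\psi\in L^2\cap L^\infty$. So the stability in (ii) can be expressed with the distance used in Theorem \ref{T2}.

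\section{Absence of internal modes for the lump}\label{S3}

\subsection{Explicit solutions of the transposed equation}
The transpose of $\mathcal M\phi=\lambda\partial_x\phi$ is
\begin{equation}\label{adj}
\partial_x^4\Upsilon-\partial_x^2\Upsilon+6Q\partial_x^2\Upsilon-\partial_y^2\Upsilon+\lambda\partial_x\Upsilon=0 .
\end{equation}

\begin{lemma}\label{explicit}
Suppose that $l^2=k^4-k^2+\lambda k$ and $d:=(4k^3+\lambda)^2-12k^4\neq0$. Put
\[
b=4k^3-2k+\lambda,\qquad x_0=-\frac{12k^2b}{d},\qquad y_0=-\frac{24k^2l}{d}.
\]
Then $\Upsilon=e^{kx+ly}\,\tau(x+x_0,y+y_0)/\tau(x,y)$ solves \eqref{adj}.
\end{lemma}

\begin{proof}
Let $D$ be Hirota's bilinear derivative. Since $(D_x^4-D_x^2-D_y^2)\tau\cdot\tau=0$, the left side of \eqref{adj} equals
\[
\tau^{-2}(D_x^4-D_x^2-D_y^2+\lambda D_x)(\tau\Upsilon)\cdot\tau .
\]
Factoring out $e^{kx+ly}$ replaces $(D_x,D_y)$ by $(D_x+k,D_y+l)$. We must therefore check that
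\[
\big(bD_x-2lD_y+(6k^2-1)D_x^2-D_y^2+4kD_x^3+D_x^4\big)(\tau+2x_0x+2y_0y+r_0)\cdot\tau=0,
\]
where $r_0=x_0^2+y_0^2$. Note that $d=b^2+4l^2$, so $r_0=144k^4/d$. The expression above is
\begin{align*}
&(24k^2+2bx_0+4ly_0)(y^2-x^2)+(8lx_0-4by_0)xy-(2br_0+24k^2x_0)x\\
&+(4lr_0+24k^2y_0)y+\big(72k^2+6bx_0-12ly_0+(12k^2-4)r_0+48kx_0\big).
\end{align*}
The first four coefficients vanish by the choice of $x_0$ and $y_0$. The last one is $576k^2d^{-1}(l^2-k^4+k^2-\lambda k)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
Take $\lambda=i\omega$ and $k=i\xi$ with $\xi\in\R$. Then $l^2=\xi^4+\xi^2-\omega\xi$ and, because $\omega\ne0$,
\[
-d=(\omega-4\xi^3)^2+12\xi^4\ge c_\omega(1+\xi^6),\qquad c_\omega>0 .
\]
Write $\Upsilon=e^{i\xi x+ly}m$, with
\[
m=m_0+lm_1,\qquad m_0=1+\frac{2x_0x+r_0}{\tau},\qquad m_1=\frac{48\xi^2}{d}\,\frac y\tau .
\]
The coefficients $x_0$, $r_0$ and $\xi^2/d$ are smooth functions of $\xi$ of orders $-1$, $-2$ and $-4$. They do not depend on the choice of the root $l$. Define
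\[
h(\xi,y)=\int_\R e^{i\xi x}\big[\phi\,(lm+\partial_ym)-m\,\partial_y\phi\big]dx .
\]
This is a finite sum of Fourier transforms of $L^2$ functions, with coefficients locally bounded in $\xi$. Hence $h(\xi,\cdot)\in L^2(\R)$ for almost every $\xi$.

We have $e^{ly}h=\int(\phi\,\partial_y\Upsilon-\Upsilon\partial_y\phi)\,dx$, and by \eqref{adj} this does not depend on $y$. To justify the integrations by parts, first integrate $\Upsilon$ in $\xi$ against a test function supported where $l\neq0$; the result is a Schwartz function of $x$. No nonzero multiple of $e^{-ly}$ lies in $L^2(\R)$. Thus $h=0$ for both choices of $l$. Separating the odd and even parts in $l$ gives
\begin{equation}\label{pair}
\begin{aligned}
\int e^{i\xi x}\big[(m_0+\partial_ym_1)\phi-m_1\partial_y\phi\big]dx&=0,\\
\int e^{i\xi x}\big[m_0\partial_y\phi-(l^2m_1+\partial_ym_0)\phi\big]dx&=0 .
\end{aligned}
\end{equation}

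For almost every $y$, \eqref{pair} has the form $(I+K(y))(\phi,\partial_y\phi)(\cdot,y)=0$. Each entry of the matrix $K(y)$ is a finite sum of operators of one type: multiplication by $1/\tau$, $x/\tau$, $y/\tau$ or one of their $y$-derivatives, followed by a Fourier multiplier in $x$. The multipliers have order at most $-1$ in the diagonal entries, $-4$ in the entry $(1,2)$, and $0$ in the entry $(2,1)$.

It follows that $K(y)$ is compact on $L^2(\R)\times H^{-1}(\R)$. It is holomorphic in the strip $|\im y|<\sqrt3$, and $\|K(y)\|\to0$ as $y\to\pm\infty$. By the analytic Fredholm theorem \cite[Theorem VI.14]{RS}, $I+K(y)$ is invertible outside a discrete set. Therefore $\phi=0$. \qed

\medskip
The next statement combines all frequencies, and allows for the modulation of the position.

\begin{proposition}\label{limit}
Let $\omega\in\R$, $A\in\mathbb C^2$ and $U\in L^2$ satisfy
\[
\mathcal MU-i\omega\partial_xU=-A\cdot\nabla\partial_xQ,\qquad \int U\nabla\Theta_0=0,\qquad\int UZ_k=0\quad(k=1,2).
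\]
Then $U=0$.
\end{proposition}

\begin{proof}
In view of the last condition, it suffices to show that $U$ is a combination of $\partial_xQ$ and $\partial_yQ$. If $\omega\ne0$, apply Theorem \ref{T1} to $U-(i\omega)^{-1}A\cdot\nabla Q$.

Let $\omega=0$. The scaling and Galilean symmetries give the $L^2$ functions $Q_1=Q+\frac12x\partial_xQ+y\partial_yQ$ and $Q_2=y\partial_xQ$, with
\[
\mathcal MQ_1=\partial_x^2Q,\qquad \mathcal MQ_2=-2\partial_x\partial_yQ .
\]
By Proposition \ref{lump}(i), $U+A_1Q_1-\frac12A_2Q_2$ is a combination of $\partial_xQ$ and $\partial_yQ$. Now
\[
\int\partial_kQ\,\nabla\Theta_0=0,\qquad\int Q_1\nabla\Theta_0=\tfrac14\|Q\|_{L^2}^2e_1,\qquad\int Q_2\nabla\Theta_0=\tfrac12\|Q\|_{L^2}^2e_2 .
\]
Hence $A=0$.
\end{proof}

\section{The transonic waves and their linearization}\label{S4}

\subsection{Uniform estimates}
For a minimizer with small $p$, put $W=(N,\nabla\Theta,\ep\nabla_\ep N)$. Let $W_0=(Q,\nabla\Theta_0,0)$. By Propositions \ref{lump}(ii) and \ref{known}(iii) and the implicit function theorem, we can translate each minimizer so that
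\[
\int NZ_k\,dz=0\quad(k=1,2),\qquad N\to Q\ \text{ and }\ \partial_X\Theta\to Q\ \text{ in every }H^r\text{ as }p\to0 .
\]
We always do so.

\begin{lemma}\label{waves}
As $p\to0$, we have $W\to W_0$ in every $H^r$ and $\Lambda W\to\Lambda W_0$ in $H^2$. For small $p$ the minimizer is unique up to translations and constant phases, its momentum is $pe_1$, and $(\ep,W)\in\R\times H^r$ depends continuously on $p$.
\end{lemma}

\begin{proof}
We use convolution equations, as in \cite{BGS1}. The real and imaginary parts of the traveling wave equation read
\[
N-\tfrac{\ep^2}2\Delta_\ep N-s\partial_X\Theta=\ep^2f_0,\qquad \Delta_\ep\Theta-s\partial_XN=\ep^2\dv_\ep f,
\]
where
\[
f_0=N^2-sN\partial_X\Theta+\frac\rho2|\nabla_\ep\Theta|^2+\frac{|\ep\nabla_\ep N|^2}{4\rho},\qquad f=N\nabla_\ep\Theta .
\]
With $\xi_\ep=(\xi_1,\ep\xi_2/\sqrt2)$, this gives
\begin{equation}\label{conv}
\hat N=2\,\frac{|\xi_\ep|^2\hat f_0+s\xi_1\xi_\ep\cdot\hat f}{|\xi_\ep|^4+|\xi|^2},\qquad
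\widehat{\nabla\Theta}=\xi\,\frac{s\xi_1\hat N+\ep^2\xi_\ep\cdot\hat f}{|\xi_\ep|^2}.
\end{equation}
Thus $W=\mathcal K_\ep\mathcal N_\ep(W)$. Here $\mathcal N_\ep=(f_0,f)$ is a smooth function of $(\ep,W)$ that vanishes to second order at $W=0$. The Fourier multiplier $\mathcal K_\ep$ satisfies
\begin{equation}\label{mult}
|\mathcal K_\ep|+|\xi\cdot\nabla_\xi\mathcal K_\ep|+|\ep\partial_\ep\mathcal K_\ep|\le C\big((1+|\xi|)^{-1/2}+\ep\big).
\end{equation}
To see this, use $|\xi_\ep|\le|\xi|\le\sqrt2|\xi_\ep|/\ep$ and $|\xi||\xi_\ep|\le(|\xi_\ep|^4+|\xi|^2)^{3/4}$. For $\xi_1\ne0$, the three symbols in \eqref{mult} have limits as $\ep\to0$, and the limit of the third is zero.

\emph{Step 1: convergence.} The second formula in \eqref{conv} gives
\[
\|\nabla_\ep\Theta\|_{H^r}\le C\|N\|_{H^r}(1+\ep^2\|\nabla_\ep\Theta\|_{H^r}),\qquad r\ge2 .
\]
So $\mathcal N_\ep(W)$ is bounded in $H^r$, and then so is $W$. In particular $\ep\partial_Y\Theta\to0$. Hence $\mathcal N_\ep(W)$ converges, and $W\to W_0$.

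Choose a cutoff function $\chi_1$ such that multiplication by $(1-\chi_1)\mathcal N_\ep'(W)$, followed by $\mathcal K_\ep$, has norm at most $1/4$ on $H^2$ for all small $p$. Applying $\Lambda$ to the equation gives
\[
\big(I-\mathcal K_\ep(1-\chi_1)\mathcal N_\ep'(W)\big)\Lambda W=\mathcal K_\ep\big(\chi_1\mathcal N_\ep'(W)\Lambda W\big)-(\xi\cdot\nabla_\xi\mathcal K_\ep)\mathcal N_\ep(W).
\]
The same computation for the difference quotients $(W(e^hz)-W(z))/h$ shows first that $\Lambda W\in H^2$. The right side converges in $H^2$, and a Neumann series gives the convergence of $\Lambda W$.

\emph{Step 2: comparison of two minimizers.} We claim that for each $\kappa>0$, any two minimizers with small enough momenta satisfy
\begin{equation}\label{lip}
\|W-W'\|_{L^2}\le\kappa\,|\ln(\ep/\ep')| .
\end{equation}
Otherwise there is a sequence of pairs, with momenta tending to zero, for which the normalized differences $F_n=(W_n-W_n')/\|W_n-W'_n\|_{L^2}$ satisfy
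\[
F_n=\mathcal K_{\ep_n}\big(\mathcal N_0'(W_0)F_n\big)+o(1)\quad\text{in }L^2 .
\]
We used here that $\ep\partial_\ep\mathcal K_\ep\to0$ strongly. Since $\mathcal N'_0(W_0)\in L^2\cap L^\infty$, \eqref{mult} shows that a subsequence of $F_n$ converges strongly to some $F\neq0$.

By \eqref{conv}, the first two components of $F$ are equal to one function $U$, which determines $F$ and solves $(\xi_1^4+|\xi|^2)\hat U=6\xi_1^2\widehat{QU}$. Thus $\mathcal MU=0$ and $\int UZ_k=0$. Proposition \ref{lump}(i) gives $U=0$, a contradiction.

Finally $p=\ep\int N\partial_X\Theta\,dz$. Together with \eqref{lip}, this yields $|\ln(\ep/\ep')|\le2|\ln(p/p')|$. Uniqueness and continuity follow. Uniqueness, applied to the reflection in $y$, gives $P_2=0$.
\end{proof}

In particular $E(\psi_{P'}/\psi_P)\to0$ as $P'\to P$. The weight
\[
\Omega=|W|+|\Lambda W|+\mathbf 1_{B_1}(z)
\]
is bounded in $L^2(dz)\cap L^\infty$ uniformly for small $p$. As $p\to0$, it converges uniformly to a function that vanishes at infinity.

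\subsection{The linearized equation}
Let $\psi=\psi_p$, let $a(t)$ be a $C^1$ curve, and write
\[
\Psi(t,\cdot+a(t))=\psi\,\Phi(t),\qquad \alpha=\dot a-ce_1,\qquad n=|\Phi|^2-1 .
\]
Put $J=\rho(2\nabla\theta-ce_1)$ and $J_\alpha=J-\rho\alpha$. Then $\dv J=0$, and \eqref{GP} becomes
\begin{equation}\label{Phi}
i\rho\,\partial_t\Phi+\dv(\rho\nabla\Phi)+iJ_\alpha\cdot\nabla\Phi+\tfrac i2(\dv J_\alpha)\Phi-(\rho^2n-\rho\,\alpha\cdot\nabla\theta)\Phi=0 .
\end{equation}
Its linearization at $\Phi=1$, $\alpha=0$ in the direction $u+iv$, with a source $G=(G_1,G_2)$, is
\begin{equation}\label{lin}
\begin{aligned}
\rho\,\partial_tu+\dv(\rho\nabla v+Ju)&=\tfrac12\alpha\cdot\nabla\rho+G_1,\\
\rho\,\partial_tv-\dv(\rho\nabla u)+J\cdot\nabla v+2\rho^2u&=\rho\,\alpha\cdot\nabla\theta+G_2 .
\end{aligned}
\end{equation}

We complete the scaling \eqref{scale} by
\[
u=-\frac{\ep^2}2U,\qquad v=-\frac\ep{\sqrt2}V,\qquad \partial_t=\frac{\ep^3}{2\sqrt2}\partial_{\mathsf t},\qquad \alpha\cdot\nabla=\frac{\ep^3}{2\sqrt2}A\cdot\nabla_z .
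\]
The energy density of the linear waves at infinity is then
\begin{equation}\label{q}
|\nabla u|^2+|\nabla v|^2+2u^2-2cu\,\partial_xv=\frac{\ep^6}4q,
\end{equation}
where
\[
q=|\nabla_\ep U|^2+|\nabla V|^2+2\ep^{-2}|U-s\partial_XV|^2 .
\]
Note that $|U|^2\le Cq$.

With $\mathbf w=se_1+\ep^2\nabla_\ep\Theta$ and $G=0$, system \eqref{lin} reads
\begin{align*}
\tfrac{\ep^2}4\rho\,\partial_{\mathsf t}U+\dv_\ep(\rho\nabla_\ep V-\rho\mathbf wU)&=\tfrac{\ep^2}4A\cdot\nabla N,\\
\tfrac{\ep^2}4\partial_{\mathsf t}V-\tfrac{\ep^2}{2\rho}\dv_\ep(\rho\nabla_\ep U)-\mathbf w\cdot\nabla_\ep V+\rho U&=\tfrac{\ep^2}4A\cdot\nabla\Theta .
\end{align*}
Add $s\partial_X$ of the second equation to the first. Since $1-s^2=\ep^2/2$, the terms of order one cancel. Restoring the source, we find for $M=\frac12(\rho U+s\partial_XV)$ the equation
\begin{equation}\label{KPe}
\partial_{\mathsf t}M+\mathcal F(U,V)=\tfrac12A\cdot\nabla(N+s\partial_X\Theta)+g,
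\end{equation}
where
\begin{align*}
\mathcal F={}&\partial_X\Big[(1-2N-2s\partial_X\Theta)\partial_XV-2\rho U\partial_X\Theta-\frac s\rho\dv_\ep(\rho\nabla_\ep U)-s\ep^2\partial_Y\Theta\,\partial_YV\Big]\\
&+\partial_Y\big[\rho\,\partial_YV-\ep^2\rho U\partial_Y\Theta\big].
\end{align*}
The source $g$ is a linear combination of $G_1$ and $\partial_X(G_2/\rho)$, with coefficients depending only on $\ep$.

The following estimate is the form in which we use Theorem \ref{T1}. Given a weight $\chi$, we write
\[
\ell=\int\chi\,(\rho U\nabla\Theta+N\nabla V)\,dz .
\]
Up to constant factors in each component, this is the linearized momentum.

\begin{proposition}\label{spec}
For each $\kappa_0>0$ there are $p_0,L,C_0>0$ with the following property. Let $p<p_0$, let $0\le\chi\le1$ with $\chi=1$ for $|z|\le L$, and let $\omega\in\R$. Suppose that the complex valued $U,V,A,g$ satisfy $\int MZ_k\,dz=0$ for $k=1,2$, and solve \eqref{KPe} in $|z|<L$ with $\partial_{\mathsf t}$ replaced by $i\omega$. Then
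\[
\int\chi\Omega|U|^2dz\le\kappa_0\Big(\int\chi q\,dz+|A|^2\Big)+C_0\big(\|g\|_{H^{-1}(B_L)}^2+|\ell|^2\big).
\]
\end{proposition}

\begin{proof}
If not, there are counterexamples with $p_n\to0$ and $L=C_0=n$, normalized by $\int\chi_nq_n+|A_n|^2=1$. Then $g_n\to0$, $\ell_n\to0$ and $\int\chi_n\Omega_n|U_n|^2\ge\kappa_0$.

Subtract constants from $V_n$ and pass to a subsequence. We may assume that $A_n\to A$, that $V_n\to V$ weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$, and that $U_n\rightharpoonup U=\partial_XV$ in $L^2_{loc}$. Here $\nabla V\in L^2(\R^2)$.

The convergence of $U_n$ is in fact strong in $L^2_{loc}$. Indeed, $\partial_XU_n$ is locally bounded in $L^2$ and $U_n-\partial_XV_n\to0$ in $L^2_{loc}$. So for a test function $\beta$,
\[
\int\beta^2|U_n-U|^2=-\int\partial_X\big(\beta^2\,\overline{(U_n-U)}\big)(V_n-V)+o(1)\to0 .
\]
Since $\Omega_n$ is uniformly small at infinity, $U\ne0$.

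In the sense of distributions,
\[
M_n\to U,\qquad \mathcal F(U_n,V_n)\to\partial_X\big((1-6Q)U-\partial_X^2U\big)+\partial_Y^2V .
\]
If $\omega_n$ were unbounded, the equation would give $U=0$. So we may assume $\omega_n\to\omega$. Differentiating the limit equation in $X$, we get $\mathcal MU-i\omega\partial_XU=-A\cdot\nabla\partial_XQ$. Moreover $\int UZ_k=0$ and
\[
0=\lim\ell_n=\int(U\nabla\Theta_0+Q\nabla V)=2\int U\nabla\Theta_0 .
\]
This contradicts Proposition \ref{limit}.
\end{proof}

\section{Asymptotic stability in the mean}\label{S5}

In this section $C$ denotes constants that do not depend on $p$. Constants $C_p$ may depend on $p$, but are locally bounded for $p\in(0,p_0)$. Neither kind depends on the radius $R$ introduced below.

\subsection{Coordinates and modulation}
A function of small energy may vanish, so we lift only a smoothed phase. Let $S$ be convolution with a bump function of integral one supported in $B_1$. Suppose $E(\Phi)\le\delta^2$, and put $\mu(x)^2=\int_{B_3(x)}e(\Phi)$. By the Poincar\'e inequality, $||S\Phi|-1|\le C\mu$. For small $\delta$ we can thus define a smooth phase $\varphi=\arg S\Phi$, and write
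\[
\Phi=e^{i\varphi}(1+w),\qquad u+iv=w+i\varphi .
\]
The same inequality gives
\begin{equation}\label{chart}
|\nabla\varphi(x)|+|\nabla^2\varphi(x)|+\|w\|_{H^1(B_1(x))}\le C\mu(x)\le C\delta .
\end{equation}
We have the exact formulas
\begin{equation}\label{exact}
n=2u+|w|^2,\qquad e^{-i\varphi}\nabla\Phi=\nabla(u+iv)+iw\nabla\varphi .
\end{equation}
With $\tilde v=v-u\im w$, we also have
\begin{equation}\label{mom}
\begin{aligned}
j:=\im(\bar\Phi\nabla\Phi)&=\nabla\tilde v+m,& m&=2u\nabla v+|w|^2\nabla\varphi,\\
\im(\bar\Phi\partial_t\Phi)&=\partial_t\tilde v+m^0,& m^0&=2u\,\partial_tv+|w|^2\partial_t\varphi .
\end{aligned}
\end{equation}

Now let $\Phi$ solve \eqref{Phi}. From $\partial_t\varphi=\im(S\partial_t\Phi/S\Phi)$ we get
\begin{equation}\label{phit}
|\partial_t\varphi(x)|\le C(1+|\alpha|)\mu(x)+C|\alpha|\,\|\nabla\psi\|_{L^2(B_1(x))}.
\end{equation}
Substituting $\Phi=e^{i\varphi}(1+w)$ in \eqref{Phi}, we see that $(u,v)$ solves \eqref{lin}. Each term of $G$ is either $O(|w|^2+|w|^3)$, or the product of one of $\alpha,\partial_t\varphi,\nabla\varphi,\nabla^2\varphi$ with a function controlled by \eqref{chart}. Hence
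\begin{equation}\label{G}
\|G\|_{L^2(B_1(x))}\le C(\delta+|\alpha|)\,\mu(x).
\end{equation}

Suppose that $\inf_aE(\Psi(t,\cdot+a)/\psi)$ is small for all $t$. We choose $a(t)$ by the conditions
\begin{equation}\label{orth}
\int MZ_k\,dz=0,\qquad k=1,2 .
\end{equation}
These conditions are $C^1$ in $(t,a)$ and do not change when $\Psi$ is multiplied by a constant phase. At $\Psi=\psi$, their derivative in $a$ is given, after scaling, by the invertible matrix $\frac12\int Z_k\partial_l(N+s\partial_X\Theta)$. Two points at which $E(\Psi(t,\cdot+a)/\psi)$ is small are close to each other, as one sees by comparing moduli. So the implicit function theorem gives a $C^1$ curve $a(t)$ that satisfies \eqref{orth} and stays close to every such point. From now on we assume that \eqref{orth} holds and that $E(\Phi(t))\le\delta^2$ for all $t$, with $\delta$ small depending on $p$.

Let $R$ be large and $\chi=\chi_0(\cdot/R)$ in the original variables. Here $\chi_0$ is smooth and radial, $0\le\chi_0\le1$, $\chi_0=1$ on $B_1$, and $\chi_0$ is supported in $B_2$. Put
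\[
\nu^2=\int_{B_{3R}}e(\Phi),\qquad \sigma^2=\int_{B_{3R}\setminus B_{R/2}}\big(e(\Phi)+e(\psi)\big).
\]
By \eqref{q}, \eqref{chart} and \eqref{exact}, after absorbing a term $C\delta^2\nu^2$,
\begin{equation}\label{equiv}
\nu^2\le C_p\Big(\int\chi q\,dz+\sigma^2\Big).
\end{equation}

Test \eqref{KPe} against $Z_k$ and use \eqref{orth}. The function $Z_k$ is an $X$-derivative, so the term $\partial_Y^2V$ can be expressed through $\partial_XV=U/s+O(\ep\sqrt q)$. With \eqref{G}, we obtain first $|\alpha|\le C_p\delta$, and then
\begin{equation}\label{A}
|A|^2\le C\int\chi\Omega U^2dz+C\ep^2\int\chi q\,dz+C_p\delta^2\nu^2 .
\end{equation}

\subsection{The virial estimate}
Multiplying \eqref{Phi} by $2\bar\Phi$ and taking imaginary parts gives
\begin{equation}\label{mass}
\rho\,\partial_tn+\dv(2\rho j+J_\alpha n)=\alpha\cdot\nabla\rho .
\end{equation}
Next let $b$ be a smooth vector field with compact support. Multiply \eqref{Phi} by $2b\cdot\nabla\bar\Phi$ and take real parts. By \eqref{mom},
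\[
2\re(i\partial_t\Phi\,\partial_k\bar\Phi)=\partial_tm_k-\partial_km^0,\qquad 2\re(i\partial_l\Phi\,\partial_k\bar\Phi)=\partial_lm_k-\partial_km_l .
\]
Integration by parts then gives
\begin{equation}\label{V}
\begin{aligned}
\frac d{dt}\int\rho\,b\cdot m={}&\int\Big[2\rho\,\partial_lb_k\re(\partial_l\Phi\,\partial_k\bar\Phi)-\dv(\rho b)(m^0+|\nabla\Phi|^2)-\tfrac12\dv(\rho^2b)n^2\Big]\\
&-\int\big((\dv b)J_\alpha+b\cdot\nabla J_\alpha-J_\alpha\cdot\nabla b\big)\cdot m\\
&+\int\Big[(\alpha\cdot\nabla\rho)\,b\cdot\nabla\tilde v+n\dv\big(\rho(\alpha\cdot\nabla\theta)b\big)\Big].
\end{aligned}
\end{equation}
This computation is valid when $\Delta\Psi\in L^2$. It extends to all solutions by Proposition \ref{known}(i), with $u\,\partial_tv$ understood as a pairing of $H^1$ and $H^{-1}$. It is important that only derivatives of $b$ and the operator $b\cdot\nabla$ acting on coefficients appear on the right.

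\begin{lemma}\label{virial}
For small $p$ there is a function $\mathcal I(t)$ with $|\mathcal I|\le C_pR$ and
\[
\ep^{-3}\frac{d\mathcal I}{dt}\ge\frac14\int\chi q\,dz-C\int\chi\Omega U^2dz-C|A|^2-C_p(\delta\nu^2+\sigma).
\]
\end{lemma}

\begin{proof}
Let $\bar\varphi(t)$ be the mean of $\varphi$ on $B_{2R}\setminus B_R$. We take $\mathcal I=\mathcal I_1+\frac12\mathcal I_2$, where
\[
\mathcal I_1=\int\chi\rho\,(x,y)\cdot m,\qquad \mathcal I_2=\int\chi\rho\big[n(\varphi-\bar\varphi)+2u\im w\big].
\]
The bound on $\mathcal I$ follows from \eqref{chart} and the Poincar\'e inequality. Below, $\simeq$ means equality up to an error bounded by
\[
C_p(\delta\nu^2+\sigma)+C\int\chi\Big[(|\eta|+|\Lambda\eta|)|\alpha\cdot\nabla v|+\big(|\alpha\cdot\nabla\theta|+|\Lambda(\alpha\cdot\nabla\theta)|\big)|u|\Big].
\]
In the scaled variables, the last integral is at most $C\ep^3|A|(\int\chi q\,dz)^{1/2}$, because $\Omega$ is bounded in $L^2$.

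\emph{Step 1.} Use \eqref{V} with $b=\chi\,(x,y)$, and put $\gamma=\Lambda\rho/\rho$. All coefficients are bounded independently of $R$. The terms containing derivatives of $\chi$ are $O(\sigma)$. By \eqref{chart}--\eqref{phit}, we may replace $n$, $\nabla\Phi$, $m$, $m^0$, $J_\alpha$ by $2u$, $\nabla(u+iv)$, $2u\nabla v$, $2u\partial_tv$, $J$, at a cost $C_p\delta\nu^2$. The last line of \eqref{V} is $\simeq0$, since
\[
\int\partial_k\eta\ b\cdot\nabla\tilde v=\int\big(\dv(\eta b)\,\partial_k\tilde v-\eta\,\partial_kb\cdot\nabla\tilde v\big).
\]
For $\beta=\gamma$ and for $\beta=1$, the second equation of \eqref{lin} and \eqref{G} give
\begin{equation}\label{uvt}
\int\chi\beta\rho\,u\,\partial_tv\simeq-\int\chi\Big[\beta\big(\rho|\nabla u|^2+uJ\cdot\nabla v+2\rho^2u^2\big)+\rho u\nabla\beta\cdot\nabla u\Big].
\end{equation}
Using $\dv(\rho\,(x,y))=(2+\gamma)\rho$, we arrive at
\begin{align*}
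\frac{d\mathcal I_1}{dt}\simeq\int\chi\Big[&(4+\gamma)\rho|\nabla u|^2-\gamma\rho|\nabla v|^2+4\rho^2u^2\\
&+2u\big((1+\gamma)J-\Lambda J\big)\cdot\nabla v+2\rho u\nabla\gamma\cdot\nabla u\Big].
\end{align*}

\emph{Step 2.} To differentiate $\mathcal I_2$, test \eqref{mass} against $\chi(\varphi-\bar\varphi)$, and test the first equation of \eqref{lin} against $2\chi\im w$. On the annulus $B_{2R}\setminus B_R$, the function $(\varphi-\bar\varphi)\nabla\chi$ is $O(\sigma)$ in $L^2$ and $O(\delta)$ in $L^\infty$. So the terms containing $\nabla\chi$ are $O(\sigma)$. By \eqref{phit},
\[
\Big|\frac{d\bar\varphi}{dt}\int\chi\rho n\Big|\le\frac{C_p\sigma}R\cdot CR\nu\le C_p\sigma .
\]
The term $\int\chi(v-\bar\varphi)\,\alpha\cdot\nabla\rho$ is $\simeq0$ after an integration by parts. Recalling that $v=\varphi+\im w$ and using \eqref{uvt}, we get
\begin{align*}
\frac12\frac{d\mathcal I_2}{dt}&\simeq\int\chi\big[\rho u\,\partial_tv+\nabla v\cdot(\rho\nabla v+Ju)\big]\\
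&\simeq\int\chi\big[\rho|\nabla v|^2-\rho|\nabla u|^2-2\rho^2u^2\big].
\end{align*}

\emph{Step 3.} Add the two identities. The quantities $\rho-1$, $J+ce_1$, $\Lambda J$, $\gamma$ and $\nabla\gamma$ are all $O(\ep^2\Omega)$. By \eqref{q}, the integrand is therefore
\[
\frac{\ep^6}4q+2|\nabla u|^2+O\big(\ep^2\Omega\,(u^2+|\nabla u|^2+|\nabla v|^2)\big).
\]
Also $|\nabla u|^2+|\nabla v|^2\le C(\ep^6q+u^2)$. So the error term is at most $C\ep^8q+C\ep^6\Omega U^2$. Since $dx\,dy=\sqrt2\,\ep^{-3}dz$ and $\sqrt2/4>1/4$, the lemma follows from Young's inequality.
\end{proof}

We also need the momentum contained in a large disc. The function $\Psi$ itself has small energy. We can therefore apply the coordinates above to $\Psi(t,\cdot+a(t))$, with $\psi$ replaced by $1$. Denote the resulting quantities by a subscript $\Psi$, and put $\Pi(t)=\int\chi\,m_\Psi$.

\begin{lemma}\label{local}
We have
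\begin{gather}
\Big|\frac{d\Pi}{dt}\Big|\le\frac CR\int_{R/2<|x-a(t)|<3R}e(\Psi),\label{Pi1}\\
\Pi=-\int\chi\eta\nabla\theta+\int\chi(2\rho u\nabla\theta-\eta\nabla v)+O(\nu^2+\sigma).\label{Pi2}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{Pi1}, use \eqref{V} with $\rho=1$, $\theta=0$, $J_\alpha=-\dot a$ and $b=\chi e_k$, and eliminate $\partial_tv$ by \eqref{lin}. Every term is at least quadratic and contains a derivative of $\chi$.

For \eqref{Pi2}, note that $\nabla\tilde v_\Psi+m_\Psi=\rho j+\rho(1+n)\nabla\theta$. Hence
\[
\Pi=\int\chi\big(-\eta\nabla\theta+\rho n\nabla\theta-\eta\nabla\tilde v+\rho m\big)+\int(\tilde v_\Psi-\theta-\tilde v)\nabla\chi .
\]
Both $\varphi_\Psi$ and $\theta+\varphi$ are local averages of the phase of $\Psi$. By \eqref{chart} and the Poincar\'e inequality, $\tilde v_\Psi-\theta-\tilde v$ differs from a constant by $O(\sigma)$ in $L^2(B_{2R}\setminus B_R)$. As $\|\nabla\chi\|_{L^2}\le C$, the last integral is $O(\sigma)$. Now use \eqref{exact} and \eqref{mom}.
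\end{proof}

\subsection{Proof of the main theorem}
We fix a small absolute constant $\kappa_0$, specified below, and then $p_0$ so small that Proposition \ref{spec} and the preceding lemmas apply. Let $p$ and $\kappa$ be as in Theorem \ref{T2}. By Proposition \ref{known}(ii) and Lemma \ref{waves}, for any small $\delta_1$ we can choose $\delta_0$ so that $E(\Psi(t,\cdot+a(t))/\psi_p)\le\delta_1^2$ for all $t$. Here $a$ is the curve given by \eqref{orth}. We write $\langle\cdot\rangle_I$ for the time average over an interval $I$.

\begin{proposition}\label{window}
Let $\delta_1$ be small enough. Consider a sequence of such solutions $\Psi_n$ with centers $a_n$, radii $R_n\to\infty$, and intervals $I_n$ with $K_n=|I_n|/R_n\to\infty$. Assume that
\begin{equation}\label{hyp}
K_n\Big\langle\int_{R_n/4<|x-a_n(t)|<4R_n}e(\Psi_n)\Big\rangle_{I_n}\to0 .
\end{equation}
Then $\langle D_{R_n}\rangle_{I_n}\to0$ along a subsequence.
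\end{proposition}

\begin{proof}
\emph{Step 1: choice of the soliton.} Define $\Pi_n$ with $R=R_n$. By \eqref{Pi1} and \eqref{hyp}, its oscillation on $I_n$ tends to zero. Along a subsequence, $\Pi_n\to P'$ uniformly on $I_n$. By \eqref{Pi2}, $|P'-pe_1|\le C_p\delta_1\le\kappa$.

By Lemma \ref{waves}, the solutions stay within a distance $\delta$ of $\psi_{P'}$, where $\delta\to0$ as $\delta_1\to0$. We rotate the axes so that $P'$ points along $e_1$, and apply the construction of this section with $\psi=\psi_{P'}$. The new centers differ from $a_n$ by at most $1$, and this changes $\Pi_n$ by $O(1/R_n)$. From now on all quantities refer to $\psi_{P'}$.

By \eqref{hyp}, and since $\psi_{P'}$ has finite energy, $\langle\sigma^2\rangle_{I_n}\to0$. In \eqref{Pi2}, both $\Pi_n$ and $-\int\chi\eta\nabla\theta$ tend to $P'$. Therefore, uniformly on $I_n$,
\begin{equation}\label{ell}
|\ell|\le C_p(\delta\nu+\sigma)+o(1).
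\end{equation}

\emph{Step 2: three inequalities.} Put
\[
\mathcal D=\Big\langle\int\chi q\,dz\Big\rangle_{I_n},\qquad \mathcal U=\Big\langle\int\chi\Omega U^2dz\Big\rangle_{I_n},\qquad \mathcal A=\langle|A|^2\rangle_{I_n}.
\]
By \eqref{equiv}, $\langle\nu^2\rangle_{I_n}\le C_p\mathcal D+o(1)$. Average Lemma \ref{virial} over $I_n$. The boundary terms are $O(1/K_n)$, so
\begin{equation}\label{i1}
\mathcal D\le C(\mathcal U+\mathcal A)+C_p\delta\mathcal D+o(1).
\end{equation}
From \eqref{A} we get
\begin{equation}\label{i2}
\mathcal A\le C\mathcal U+(C\ep^2+C_p\delta^2)\mathcal D+o(1).
\end{equation}

Let $\beta(t)$ be a smooth cutoff function supported in $I_n$, with bounded derivative, and equal to one except within distance one of the endpoints. Then $\beta\,(U,V,A)$ satisfies \eqref{orth}, and solves \eqref{KPe} with the source $\beta g+(\partial_{\mathsf t}\beta)M$. Take the Fourier transform in time, apply Proposition \ref{spec} at each frequency, and use Plancherel's theorem. The two ends of $I_n$ contribute $O(1/|I_n|)$ to the averages. By \eqref{G}, $\|g\|_{H^{-1}(B_L)}\le C_p\delta\nu$. Together with \eqref{ell}, this gives
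\begin{equation}\label{i3}
\mathcal U\le\kappa_0(\mathcal D+\mathcal A)+C_p\delta^2\mathcal D+o(1).
\end{equation}

The constants $C$ in \eqref{i1} and \eqref{i2} do not depend on $\kappa_0$ or $p$. Choose first $\kappa_0$, then $p_0$, and finally $\delta_1$ small. The three inequalities then give $\mathcal D\le\frac12\mathcal D+o(1)$. Hence $\langle\nu^2\rangle_{I_n}\to0$. Since $D_{R_n}\le\nu^2$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The quantity $D_R$ is at most $\delta_1^2$ and is nondecreasing in $R$. Suppose that \eqref{mean} fails. Then there are solutions $\Psi_n$, radii $r_n\ge1$ and intervals $I_n'$ such that
\[
\lambda_n:=|I_n'|/r_n\to\infty,\qquad \langle D_{r_n}\rangle_{I_n'}\ge c_0>0 .
\]

Consider the radii $R=16^ir_n$ with $\lambda_n^{1/4}\le16^i\le\lambda_n^{1/2}$. The annuli $R/4<|x-a_n(t)|<4R$ are disjoint, and their number is comparable to $\ln\lambda_n$. The total energy is bounded. So for one of these radii, $R_n$, the average over $I_n'$ of the energy in the annulus is at most $C/\ln\lambda_n$.

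Divide $I_n'$ into equal subintervals of length comparable to $R_n(\ln\lambda_n)^{1/2}$. By Chebyshev's inequality, the average energy in the annulus is at most $(\ln\lambda_n)^{-3/4}$ on all but a vanishing proportion of them. For large $n$, one of these good subintervals, $I_n$, satisfies $\langle D_{R_n}\rangle_{I_n}\ge c_0/2$. But \eqref{hyp} holds on $I_n$, and this contradicts Proposition \ref{window}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
By \eqref{mean},
\[
\frac1T\int_0^TD_{R(t)}(t)\,dt\le\Gamma(T/R(T))\to0 .
\]
A bounded nonnegative function whose Ces\`aro means tend to zero converges to zero along a set of density one. This proves (i).

For (ii), choose $R_n\to\infty$ and $t_n\ge0$ with $D_{R_n}(t_n)\to0$. Along a subsequence the corresponding momenta converge to some $P$. The hypothesis and Lemma \ref{waves} give $\inf_aE(\Psi(t_n,\cdot+a)/\psi_P)\to0$. Now apply the orbital stability of $\psi_P$ backward in time from $t_n$. We find $\inf_aE(\Psi(0,\cdot+a)/\psi_P)=0$. Hence $\Psi(0)$ is a translate of $\psi_P$, up to a constant phase.
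\end{proof}

\end{document}
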